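\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\vep}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\pf}{\noindent{\bf Proof.}\quad}
\newcommand{\pfof}[1]{\noindent{\bf Proof of #1.}\quad}
\newcommand{\eop}{\hfill\rule{1ex}{1ex}\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1.}}

\begin{document}
\title{\bf Generic blow-up of focusing wave equations\\ in dimension at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract} Let $N\le 3$ and $p>1$. Among the regular data for which the solution of $\partial_t^2u-\Delta u=|u|^{p-1}u$ in $\R^N$ blows up in finite time, an open dense set produces the rate and the profile of the associated ordinary differential equation. No condition of symmetry, sign or size is imposed, and $p$ may be energy critical or supercritical.}

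\section{Introduction}

Let $N\in\{1,2,3\}$ and $p>1$. We study the focusing wave equation
\begin{equation}\label{nlw}
\left\{\begin{array}{ll}
\partial_t^2u-\Delta u=|u|^{p-1}u, & x\in\R^N,\ t>0,\\[1mm]
(u,\partial_tu)|_{t=0}=\vfi,
\end{array}\right.
\end{equation}
with real data $\vfi$ in $\cH=H^k(\R^N)\times H^{k-1}(\R^N)$, where $k>1+N/2$ is a fixed real number. It has been known since the work of Keller \cite{Ke} that solutions may become infinite in finite time. The model for this behaviour is given by the functions
\begin{equation}\label{model}
\pm\kappa\,(T-t)^{-a},\qquad a=\frac2{p-1},\quad \kappa^{p-1}=a(a+1),
\end{equation}
which solve the equation and do not depend on $x$.

In general $u$ is defined on a maximal set $\Omega=\{(x,t):0\le t<T(x)\}$, where $T$ is either $1$-Lipschitz or identically infinite. Let $T_*=\inf T$ be the blow-up time, and let $\cB\subset\cH$ be the set of data with $T_*<\infty$. For such data the blow-up set $S=\{x:T(x)=T_*\}$ is compact and not empty. Put $d=T(x)-t$. We say that $x_0\in S$ is {\it of ODE type}, with sign $\pm$, if
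\begin{equation}\label{ode}
d^{\,a}u\to\pm\kappa,\qquad d^{\,a+1}\partial_tu\to\pm a\kappa,\qquad d^{\,a+1}\nabla u\to0
\end{equation}
as $(x,t)\to(x_0,T_*)$ in $\Omega$. We denote by $\cO_\pm$ the set of $\vfi\in\cB$ for which all the points of $S$ are of ODE type with sign $\pm$, and we set $\cO=\cO_+\cup\cO_-$.

When $N=1$, Merle and Zaag \cite{MZ07,MZ08} showed that (\ref{model}) gives the profile at every point of $S$. For $N=3$ this is false. There are other self-similar solutions when $p=3$ and when $p\ge7$ is odd \cite{BBMW,BMW}, and for $p=5$ there are solutions which blow up by concentrating a soliton \cite{KST}. The numerical study of radial solutions by Bizo\'n, Chmaj and Tabor \cite{BCT} led to the conjecture that all such regimes are exceptional, and that {\it generic blow-up is of ODE type}.

The results known to us in this direction are of three kinds. First, Caffarelli and Friedman \cite{CF} obtained the ODE behaviour for $N\le3$ when the data satisfy inequalities which force $u\ge0$ and $\partial_tu>|\nabla u|$. Second, Merle and Zaag \cite{MZ03,MZ05} found the blow-up rate, in averaged norms, for arbitrary data when $p\le 1+4/(N-1)$. Third, there is a perturbation theory. The stability of (\ref{model}) was proved by Donninger and Sch\"orkhuber \cite{DS1,DS2}, by Merle and Zaag \cite{MZ15}, by Donninger \cite{Do}, and for all powers and dimensions by Ostermann \cite{Os}. The instability of solutions from \cite{KST} was proved by Krieger and Nahas \cite{KN}. These last theorems describe neighbourhoods of particular solutions, and leave room for other stable regimes elsewhere in the space of data.

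We prove the conjecture for every $p>1$, with or without radial symmetry.

\begin{theorem}\label{T}
Let $N\le3$ and $p>1$.

\noindent{\rm (i)} The set $\cO$ is open in $\cH$ and dense in $\cB$. In particular $\cB\setminus\cO$ is nowhere dense in $\cH$.

\noindent{\rm (ii)} For every $\vfi\in\cH$ and every positive $\psi\in H^{k-1}(\R^N)$, the set of $\mu\in\R$ such that $\vfi+\mu(0,\psi)\in\cB\setminus\cO$ has Lebesgue measure zero.

\noindent Both statements also hold in the subspace of radial data.
\end{theorem}

Thus no other kind of blow-up is stable in $\cH$. We shall also see that, for generic data in $\cB$, the set $S$ is a single point.

The proof starts from the fact that the ODE behaviour follows from purely qualitative information on the gradient. The next statement is close in spirit to \cite{CF}, and has an elementary proof.

\begin{theorem}\label{T2}
Let $\vfi\in\cB$ and $x_0\in S$. Suppose that
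\begin{equation}\label{cond}
u\to\infty,\qquad \partial_tu\to\infty,\qquad |\nabla u|=o(\partial_tu)
\end{equation}
as $(x,t)\to(x_0,T_*)$ in $\Omega$. Then $d^{\,a}u\to\kappa$ in the same limit, and the Lipschitz constant of $T$ on $\{|x-x_0|<\rho\}$ tends to $0$ with $\rho$.
\end{theorem}

Condition (\ref{cond}) is the hyperbolic counterpart of the one which Porretta and V\'eron \cite{PV} established for solutions of $\Delta u=g(u)$ blowing up on a sphere, and we verify it by their method. They compare $u$ with its images under the symmetries of the equation. A barrier controls the first differences from both sides, and the convexity of $g$ at infinity controls the second differences from one side. No expansion of $u$ is needed.

Here the symmetries are the translations of space-time. The maximum principle is replaced by the positivity of the fundamental solution, as in \cite{Ke,CF}; the paper \cite{CF} also uses convexity to bound second derivatives. Our barrier is the derivative of the solution with respect to the parameter $\mu$ of Theorem \ref{T}. The main point is that this barrier is comparable to $\partial_tu$ as soon as the blow-up time has a finite derivative in $\mu$, which happens almost everywhere by monotonicity. This use of Lebesgue's theorem goes back to Struwe \cite{St}. Ordered families of solutions have been used to obtain generic properties by Matano and Merle \cite{MM} for the radial heat equation, and by Figalli, Ros-Oton and Serra \cite{FRS} for the obstacle problem.

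\section{Proof of the results}

Points of space-time are written $X=(x,t)$, increments are written $e=(e',e_0)$, and $Du=(\nabla u,\partial_tu)$. The function $f(u)=|u|^{p-1}u$ is $C^1$ and increasing on $\R$, and convex on $[0,\infty)$. Note that $ap=a+2$. For $0\le\tau\le t$ we set
$$
J_\tau(X)=\{(y,s):\ s\ge\tau,\ |y-x|\le t-s\}.
$$
Let $\sigma$ be the image of the normalized area of the sphere $S^2$ under the orthogonal projection of $\R^3$ onto $\R^N$, and define
$$
MF(X,r)=\int F(x+r\omega,t-r)\,d\sigma(\omega),\qquad
E_\tau F(X)=\int_0^{t-\tau}r\,MF(X,r)\,dr .
$$
By Kirchhoff's formula and the method of descent, $E_\tau F$ is the solution of $(\partial_t^2-\Delta)w=F$ with zero data at time $\tau$. The operator $E_\tau$ is positive, and $E_\tau1=(t-\tau)^2/2$. Its square is given by the Riesz kernel \cite{Ri}:
\begin{equation}\label{riesz}
E_\tau E_\tau F(X)=\int_{J_\tau(X)}\cK(X-Y)F(Y)\,dY,
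\end{equation}
where $\cK(x,t)=c_N(t^2-|x|^2)^{(3-N)/2}$ if $|x|<t$, with $c_N>0$, and $\cK=0$ elsewhere.

Let $g$ be the free wave with data $\vfi$. By Sobolev's embedding, on each strip $\{0\le t\le\tau\}$ the function $g$ is $C^1$, tends to zero as $|x|\to\infty$, and depends continuously on $\vfi$ in the $C^1$ norm. A solution of (\ref{nlw}) means a continuous solution of
\begin{equation}\label{duh}
u=g+E_0f(u).
\end{equation}
We use the following standard consequences of the contraction principle and Gronwall's lemma (see \cite{Al,CF} for this framework).

\smallskip
\noindent(A) Among the relatively open subsets of $\R^N\times[0,\infty)$ which contain $J_0(X)$ whenever they contain $X$, there is a largest one, $\Omega$, on which (\ref{duh}) has a solution. The solution is unique, belongs to $C^1(\Omega)$, and satisfies the equation in the sense of distributions.

\noindent(B) A compact set $Z\subset\Omega$ remains in the domain of the solution when $\vfi$ is slightly perturbed, and the solution varies continuously in $C^1(Z)$. Along a line of data, the solution is a $C^1$ function of $X$ and of the parameter.

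\noindent(C) For each $\tau>0$ there is $R$ such that the solutions with data close to $\vfi$ are defined, and bounded by $1$, on $\{|x|\ge R,\ 0\le t\le\tau\}$.

\smallskip
\noindent It follows that $u$ is bounded on $\{t\le\tau\}$ for $\tau<T_*$, that $T_*$ is lower semicontinuous on $\cH$, and that $S$ is compact and not empty if $T_*<\infty$. We also need a comparison principle and a continuation criterion.

\begin{lemma}\label{comp}
All the functions in {\rm (i)} and {\rm (ii)} are assumed continuous on a cone $J_\tau(X)$, and the relations are understood on this cone.

\noindent{\rm (i)} If $V\ge0$ and $w\ge E_\tau(Vw)$, then $w\ge0$.

\noindent{\rm (ii)} If $v_i=G_i+E_\tau f(v_i)$ for $i=1,2$, and $G_1\le G_2$, then $v_1\le v_2$.

\noindent{\rm (iii)} If $\vfi\in\cB$ and $P=(x,T(x))$, then $u$ is unbounded in the interior of $J_0(P)$.
\end{lemma}

\pf The maximum $m(s)$ of the negative part of $w$ on the section of the cone at time $s$ satisfies $m(s)\le C\int_\tau^sm$, so it vanishes. This proves (i). For (ii), take $w=v_2-v_1$ and $V=\int_0^1f'(v_1+\lambda w)\,d\lambda\ge0$.

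If (iii) fails, then $|u|\le C$ on $J_0(P)\cap\Omega$. Let $Q=(y,s)$ be a point of the compact set $J_0(P)\setminus\Omega$ with $s$ minimal, and let $0<\tau<s$. The set $J_0(Q)\cap\{t\le\tau\}$ is compact in $\Omega$. Hence, if $Q'=Q+(0,\delta)$ with $\delta>0$ small, $u$ is defined and $|u|\le C+1$ on $J_0(Q')\cap\{t\le\tau\}$. On $J_\tau(Q')$ equation (\ref{duh}) takes the form $u=G+E_\tau f(u)$, where the continuous function $G$ is determined by $g$ and by these values of $u$. It is bounded independently of $\tau$ and $\delta$. If $s+\delta-\tau$ is small enough, this equation is solved by contraction. Then $Q\in\Omega$, a contradiction.
\eop

\pfof{Theorem \ref{T2}} Put $P=(x_0,T_*)$ and fix a small $\eta\in(0,1/4)$. Choose a ball $B\subset\R^{N+1}$ of center $P$ and radius $\rho<T_*$ such that $u>0$ and $|\nabla u|\le\eta\,\partial_tu$ in $B\cap\Omega$. Then
\begin{equation}\label{mono}
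\begin{array}{c}
u \mbox{ is nondecreasing along every segment in } B\cap\Omega\\
\mbox{whose direction satisfies } e_0\ge\eta|e'|.
\end{array}
\end{equation}

\step{Step 1: flatness of the blow-up surface} Let $\bar P$ be a point of the graph of $T$ with $|\bar P-P|<\rho/8$. Lemma \ref{comp}(iii) gives points $Y_n$ interior to $J_0(\bar P)$ with $|u(Y_n)|\to\infty$. For large $n$ their times exceed $T_*-\rho/8$, so that $Y_n\in B$ and $u(Y_n)\to+\infty$. If $X\in\Omega$ is close enough to $\bar P$, then $Y_n\in J_0(X)$, and $u(X)\ge u(Y_n)$ by (\ref{mono}). Thus $u(X)\to\infty$ as $X\to\bar P$ in $\Omega$.

Now let $x,y$ be close to $x_0$, and let $t<T(x)$ be close to $T(x)$. Along the segment from $(x,t)$ to $(y,t-\eta|x-y|)$, the function $u$ does not increase as long as the segment stays in $\Omega$. By the previous paragraph the segment cannot reach the graph of $T$. Hence $T(y)\ge T(x)-\eta|x-y|$, which proves the assertion on $T$.

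\step{Step 2: reduction to a differential equation} Let $\delta=\rho/20$ and $|x-x_0|\le\delta/2$, so that $T_*\le T(x)\le T_*+\delta/2$. Set
$$
v(r)=u(x,T(x)-r),\qquad z(r)=\int_r^\delta(s-r)\,v(s)^p\,ds .
$$
Let $0<r\le\delta$, $t=T(x)-r$ and $X=(x,t)$. If $|y-x|\le s\le\delta$, the segments joining $(y,t-s)$ to $(x,t-s\pm\eta s)$ lie in $J_0(X)\cap B$. By (\ref{mono}),
$$
v(r+(1+\eta)s)\le u(y,t-s)\le v(r+(1-\eta)s).
$$
Since $u$ is bounded on $\{t\le T_*-\delta/4\}$, we have
$$
v(r)=\int_0^\delta s\,M(u^p)(X,s)\,ds+O(1),\qquad
\int_0^\delta s\,v(r+\lambda s)^p\,ds=\frac{z(r)}{\lambda^2}+O(1)
$$
for $\lambda=1\pm\eta$, uniformly in $x$ and $r$. Therefore
$$
(1+\eta)^{-2}z-C\le v\le(1-\eta)^{-2}z+C .
$$
Recall that $v\to\infty$ as $(x,r)\to(x_0,0)$. Hence there is $r_1\in(0,\delta)$ such that
$$
v=(1+O(\eta))\,z,\qquad z''=v^p=(1+O(\eta))\,z^p
$$
for $r\le r_1$ and $|x-x_0|\le r_1/2$. The constants in $O(\eta)$ depend only on $p$. The values $z(r_1)$ and $z'(r_1)$ are bounded uniformly in these $x$. We multiply by $z'<0$ and integrate from $r$ to $r_1$. For $(x,r)$ close enough to $(x_0,0)$ this gives
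$$
(z')^2=(1+O(\eta))\,\frac{2}{p+1}\,z^{p+1}.
$$
By Step 1, $z(r)\to\infty$ as $r\to0$ for each such $x$. One more integration yields $z=(1+O(\eta))\kappa r^{-a}$, and the same estimate holds for $v$. As $\eta$ is arbitrary, the proof is complete.
\eop

We now introduce the parameter. Given $\psi\in H^{k-1}(\R^N)$ with $\psi\ge0$, let
$$
\gamma(x,t)=t\int\psi(x+t\omega)\,d\sigma(\omega)\ge0
$$
be the free wave with data $(0,\psi)$. If $\psi>0$, then $\gamma>0$ for $t>0$. We denote by $u^\mu$, $\Omega^\mu$ and $T_*(\mu)$ the solution, the domain and the blow-up time for the data $\vfi+\mu(0,\psi)$, and we omit $\mu$ when it is zero. By Lemma \ref{comp},
\begin{equation}\label{order}
u^\mu\le u^\nu\quad\mbox{in }\Omega^\mu\cap\Omega^\nu\qquad\mbox{if }\mu\le\nu .
\end{equation}
The barrier mentioned in the introduction is $h=\partial_\mu u^\mu|_{\mu=0}\ge0$. Theorem \ref{T} will be derived from the following criterion.

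\begin{theorem}\label{crit}
Let $\vfi\in\cB$ and $\psi>0$. Then $\vfi\in\cO_+$ if and only if
\begin{equation}\label{H}
\begin{array}{rl}
{\rm (a)}& u\mbox{ is bounded from below on }\{t<T_*\},\\[1mm]
{\rm (b)}& T_*(\mu)\ge T_*-A\mu\ \mbox{ for some }A>0\mbox{ and all small }\mu>0 .
\end{array}
\end{equation}
\end{theorem}

The proof rests on several lemmas. The first is a bound of Keller--Osserman type, obtained by the test function method (see \cite{MP}).

\begin{lemma}\label{KO}
Let $v\ge0$ be a continuous solution of $\partial_t^2v-\Delta v=v^p$, in the sense of distributions, in a ball of radius $\rho$ of $\R^{N+1}$. Then $\inf v\le C\rho^{-a}$, where $C=C(N,p)$.
\end{lemma}

\pf By scaling we may take $\rho=1$. Let $\zeta\ge0$ be a fixed nonzero smooth function with compact support in the ball, and let $\chi=\zeta^{2p/(p-1)}$. Then $|D^2\chi|\le C\chi^{1/p}$, and
$$
\int v^p\chi=\int v\,(\partial_t^2-\Delta)\chi\le C\Big(\int v^p\chi\Big)^{1/p}.
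$$
Hence $(\inf v)^p\int\chi\le\int v^p\chi\le C$.
\eop

To compare $u$ with its translates, we restart (\ref{duh}) at a time $\tau\in(0,T_*)$. For $t\ge\tau$ and small $e$, set
\begin{equation}\label{G}
G^\mu_\tau(X,e)=(g+\mu\gamma)(X+e)+\int_{t-\tau}^{t+e_0}r\,M\big(f(u^\mu)\big)(X+e,r)\,dr .
\end{equation}
Whenever $X+e\in\Omega^\mu$, this is well defined and
\begin{equation}\label{restart}
u^\mu(X+e)=G^\mu_\tau(X,e)+E_\tau\big[f(u^\mu(\cdot+e))\big](X).
\end{equation}
Formula (\ref{G}) involves $u^\mu$ only at times between $0$ and $\tau+e_0$. Thus, for small $e$ and $\mu$, it makes sense for {\it all} $X$ with $t\ge\tau$, inside $\Omega^\mu$ or not. By (B) it defines a $C^1$ function of $(X,e,\mu)$, which depends continuously on $\vfi$ in $C^1$ on compact sets. Moreover $\partial_\mu G^\mu_\tau(X,e)\ge\gamma(X+e)$, by (\ref{order}).

Given $x_0\in S$, we shall write
$$
P=(x_0,T_*),\qquad \Gamma_\tau=J_\tau\big((x_0,2T_*-\tau)\big).
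$$
The cones $\Gamma_\tau$ are compact neighbourhoods of $P$ which decrease to $\{P\}$ as $\tau$ increases to $T_*$. If $X\in\Gamma_\tau$, then $J_\tau(X)\subset\Gamma_\tau$.

\begin{lemma}\label{first}
Let $x_0\in S$ and $0<\tau<T_*$. Suppose that $\psi\ge0$ and that $\gamma>0$ on $\Gamma_\tau$. There exist $L,\vep_0>0$ such that, for $X\in\Gamma_\tau\cap\Omega$, $|e|\le\vep_0$ and $\mu\ge L|e|$,
\begin{equation}\label{diff1}
u^{-\mu}(X+e)\le u(X)\le u^\mu(X+e),
\end{equation}
each inequality being valid whenever its two sides are defined. Moreover
\begin{equation}\label{grad}
|Du|\le Lh\qquad\mbox{in }\Gamma_\tau\cap\Omega .
\end{equation}
\end{lemma}

\pf Choose $\vep_0,c,C>0$ such that $\gamma(Y+e)\ge c$ and $|G_\tau(Y,e)-G_\tau(Y,0)|\le C|e|$ for $Y\in\Gamma_\tau$ and $|e|\le\vep_0$. Put $L=C/c$. If $X+e\in\Omega^\mu$, then (\ref{order}) and (\ref{G}) give
$$
G^\mu_\tau(Y,e)\ge G_\tau(Y,e)+c\mu\ge G_\tau(Y,0)\qquad\mbox{for }Y\in J_\tau(X).
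$$
The upper bound in (\ref{diff1}) follows from (\ref{restart}) and Lemma \ref{comp}(ii). The lower bound is proved in the same way. Taking $\mu=L|e|$ in the upper bound and letting $e\to0$ in an arbitrary direction, we obtain (\ref{grad}).
\eop

Since $f$ is convex only on $[0,\infty)$, we must know that $u$ is positive near $P$ before we can estimate second differences. In the elliptic problem the corresponding fact is part of the boundary condition. Here it requires a proof.

\begin{lemma}\label{large}
Let $\vfi\in\cB$, $\psi>0$ and $x_0\in S$, and assume {\rm (\ref{H})}. Then $u(X)\to\infty$ as $X\to P$ in $\Omega$.
\end{lemma}

\pf We write $u_\pm=\max(\pm u,0)$.

\step{Step 1: upper bound in the backward cone} We apply Lemma \ref{first} with $\tau=T_*/2$. Let $X\in J_0(P)$ with $r=T_*-t>0$ small, and put $\mu=r/(2A)$. By (\ref{H})(b), $u^\mu$ is defined at all times less than $T_*-r/2$. By (\ref{diff1}), $u^\mu\ge u(X)$ in the ball of center $X$ and radius $\min(\mu/L,r/4)$. If $u(X)>0$, Lemma \ref{KO} gives $u(X)\le Cr^{-a}$. Therefore
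\begin{equation}\label{typeI}
u_+\le C\,(T_*-t)^{-a}\qquad\mbox{in }J_0(P)\setminus\{P\}.
\end{equation}

\step{Step 2: this rate is attained along a sequence} By (\ref{H})(a) and (\ref{duh}), we have $u_-\le C_1+E_{T_*}(u_-^p)$ in $\Omega\cap\{T_*\le t\le T_*+1\}$. Choose $\delta\in(0,1)$ with $\delta^2(C_1+1)^p<1$. A continuity argument in each backward cone shows that $u_-\le C_1+1$ in $\Omega\cap\{T_*\le t\le T_*+\delta\}$. Consequently, for some $C_0>0$,
\begin{equation}\label{pot}
|u-E_0(u_+^p)|\le C_0\qquad\mbox{in }\Omega\cap\{t\le T_*+\delta\}.
\end{equation}
For $t<T_*$, let $m(t)$ be the maximum of $u_+$ on the section of $J_0(P)$ at time $t$. Then
$$
m(t)\le z(t):=C_0+\int_0^t(t-s)\,m(s)^p\,ds .
$$
By Lemma \ref{comp}(iii), $z(t)\to\infty$ as $t\to T_*$. From $0\le z''\le z^p$ and $z'(0)=0$ we get $(z')^2\le\frac2{p+1}z^{p+1}$, and so $z\ge\kappa(T_*-t)^{-a}$. On the other hand, $m=o((T_*-t)^{-a})$ would imply $z=o((T_*-t)^{-a})$. Hence there are $\eta>0$ and points $X_n=(x_n,T_*-r_n)\in J_0(P)$ such that
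\begin{equation}\label{seq}
r_n\to0^+,\qquad u(X_n)\ge\eta\,r_n^{-a}.
\end{equation}

\step{Step 3: propagation of the lower bound} Let $\Lambda>1$ be a constant to be chosen. For large $n$ we put
$$
r=r_n,\qquad \tau=T_*-\Lambda r>0,\qquad w=E_\tau(u_+^p).
$$
By (\ref{typeI}), at a point of $J_\tau(X_n)$ the times before $\tau$ contribute to $E_0(u_+^p)$ at most $C\int_0^\tau(T_*-s)^{-a-1}ds$. The later times are estimated in the same way. In view of (\ref{pot}), this gives
$$
u_+\le C(\Lambda r)^{-a}+w,\qquad w\le Cr^{-a}\qquad\mbox{in }J_\tau(X_n),
$$
with $C$ independent of $n$ and $\Lambda$. It follows that $u_+^p\le C(\Lambda r)^{-a-2}+Cr^{-2}w$ in this cone. We insert this in the definition of $w$ and use (\ref{seq}):
$$
\eta r^{-a}\le C(\Lambda r)^{-a}+w(X_n)\le C(\Lambda r)^{-a}+Cr^{-2}E_\tau w(X_n).
$$
We can therefore fix $\Lambda$ so that $E_\tau w(X_n)\ge c\,r^{2-a}$, with $c>0$ independent of $n$.

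The kernel $\cK$ is lower semicontinuous. Since $X_n\in J_0(P)$, the reverse triangle inequality for the Lorentz length gives $\cK(P-Y)\ge\cK(X_n-Y)$ for all $Y$. By (\ref{riesz}) and Fatou's lemma,
\begin{equation}\label{fatou}
\liminf_{\Omega\ni X\to P}E_\tau w(X)\ge\int_{J_\tau(X_n)}\cK(P-Y)\,u_+^p(Y)\,dY\ge E_\tau w(X_n)\ge c\,r^{2-a}.
\end{equation}
Next, (\ref{pot}) gives $w\le u+C_0$. For $X\in\Omega$ close to $P$ we have $t-\tau\le2\Lambda r$, and H\"older's inequality yields
$$
E_\tau w(X)\le E_\tau(u_+)(X)+Cr^2\le Cr^{2-2/p}\,w(X)^{1/p}+Cr^2 .
$$
Together with (\ref{fatou}), this shows that $\liminf_{X\to P}w(X)\ge c'r^{2-ap}=c'r^{-a}$ for large $n$, with $c'>0$ independent of $n$. Thus $\liminf_{X\to P}u(X)\ge c'r_n^{-a}-C_0$, and we let $n\to\infty$.
\eop

\begin{lemma}\label{second}
Under the assumptions of Lemma {\rm\ref{large}}, the point $x_0$ is of ODE type with sign $+$.
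\end{lemma}

\pf By Lemma \ref{large} we can choose $\tau<T_*$ and $\vep_0>0$ such that $u>0$ at all points of $\Omega$ within distance $\vep_0$ of $\Gamma_\tau$. We may also assume that $G^\mu_\tau(X,e)$ is of class $C^1$ for $X\in\Gamma_\tau$ and $|e|+|\mu|\le\vep_0$.

\step{Step 1: one-sided estimate of second order} Consider the Taylor remainder
$$
R=G^\mu_\tau(\cdot,e)-G_\tau(\cdot,0)-e\cdot\partial_eG-\mu\,\partial_\mu G,
$$
where $\partial_eG$ and $\partial_\mu G$ are the derivatives of $G^\mu_\tau(\cdot,e)$ at $(e,\mu)=(0,0)$. The function
$$
\theta(e,\mu)=\max_{\Gamma_\tau}|R|\,\Big/\min_{\Gamma_\tau}\gamma
$$
is continuous, and $\theta(e,\mu)=o(|e|+|\mu|)$. We claim that
\begin{equation}\label{tan}
u^\mu(X+e)\ge u(X)+e\cdot Du(X)+\big(\mu-\theta(e,\mu)\big)h(X)
\end{equation}
whenever $X\in\Gamma_\tau\cap\Omega$, $\mu\ge0$, $|e|+\mu\le\vep_0$ and $X+e\in\Omega\cap\Omega^\mu$.

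Indeed, differentiation of (\ref{restart}) gives
$$
Du=\partial_eG+E_\tau\big(f'(u)Du\big),\qquad h=\partial_\mu G+E_\tau\big(f'(u)h\big).
$$
On $J_\tau(X)$ we have $u>0$ and $u^\mu(\cdot+e)\ge u(\cdot+e)>0$. By convexity,
$$
f(u^\mu(\cdot+e))-f(u)\ge f'(u)\big(u^\mu(\cdot+e)-u\big)
$$
on this cone. Since $\partial_\mu G\ge\gamma$, the function $w=u^\mu(\cdot+e)-u-e\cdot Du-(\mu-\theta)h$ satisfies
$$
w\ge R+\theta\,\partial_\mu G+E_\tau\big(f'(u)w\big)\ge E_\tau\big(f'(u)w\big).
$$
Now (\ref{tan}) follows from Lemma \ref{comp}(i).

\step{Step 2: direction of the gradient} We first use (\ref{tan}) with $\mu=0$ and with $X+e$ equal to the fixed point $P-(0,\vep_0/2)$. In view of (\ref{grad}), we get $u\le C+Ch$ near $P$. Hence $h(X)\to\infty$ as $X\to P$.

By (\ref{grad}) the ratio $Du/h$ is bounded. Let $\xi=(\xi',\xi_0)$ be its limit along some sequence $X_n\to P$ in $\Omega$. Fix a small pair $(e,\mu)$ with
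\begin{equation}\label{adm}
\mu\ge0,\qquad e_0<-A\mu .
\end{equation}
By (\ref{H})(b), $P+e\in\Omega\cap\Omega^\mu$. We write (\ref{tan}) at $X_n$ with the increment $P+e-X_n$. The left-hand side is then a fixed finite number. We drop the positive term $u(X_n)$, divide by $h(X_n)$ and pass to the limit, which gives
$$
e\cdot\xi+\mu\le\theta(e,\mu).
$$
The set (\ref{adm}) is invariant under dilations, and $\theta=o(|e|+\mu)$. So $e\cdot\xi+\mu\le0$ on the whole of this set. As $e'$ is unrestricted, $\xi'=0$. Letting $e_0\to-A\mu$, we find $\xi_0\ge1/A$. This holds for every limit $\xi$, and therefore
\begin{equation}\label{dir}
|\nabla u|=o(h)\ \mbox{ as }X\to P,\qquad h\le2A\,\partial_tu\ \mbox{ near }P .
\end{equation}

\step{Step 3: the asymptotics} Lemma \ref{large} and Step 2 show that (\ref{cond}) holds. By Theorem \ref{T2}, $d^{\,a}u\to\kappa$. Fix $\lambda$ with $0<|\lambda|<1$, and apply (\ref{tan}) with $\mu=0$ and $e=(0,\lambda d)$. By (\ref{dir}) we have $\theta h=o(d)\,\partial_tu$. After multiplication by $d^{\,a}$ we obtain
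$$
\kappa\big((1-\lambda)^{-a}-1\big)+o(1)\ge(\lambda+o(1))\,d^{\,a+1}\partial_tu\qquad\mbox{as }X\to P .
$$
Letting $\lambda\to0^+$ gives $\limsup d^{\,a+1}\partial_tu\le a\kappa$, and letting $\lambda\to0^-$ gives $\liminf d^{\,a+1}\partial_tu\ge a\kappa$. The last limit in (\ref{ode}) now follows from (\ref{cond}).
\eop

The next lemma gives the converse, in a form which is stable under perturbation.

\begin{lemma}\label{open}
Let $\vfi\in\cO_+$ and $\psi>0$. Then all data $\tilde\vfi$ close enough to $\vfi$ belong to $\cB$ and satisfy {\rm (\ref{H})}. Moreover, any given neighbourhood of $S$ contains the blow-up set of $\tilde\vfi$ when $\tilde\vfi$ is close enough to $\vfi$.
\end{lemma}

\pf A tilde marks the objects associated with $\tilde\vfi$.

\step{Step 1: an open positivity condition} Let $x_0\in S$. We write $G_\tau=G_\tau(\cdot,0)$ and $H_\tau=\partial_{e_0}G_\tau(\cdot,0)$. For $\tau_1<\tau<T_*$ and $t\ge\tau$, formula (\ref{G}) gives
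\begin{equation}\label{incr}
\begin{split}
(G_\tau-G_{\tau_1})(X)&=\int_{t-\tau}^{t-\tau_1}r\,M\big(f(u)\big)(X,r)\,dr,\\
(H_\tau-H_{\tau_1})(X)&=\int_{t-\tau}^{t-\tau_1}r\,M\big(f'(u)\partial_tu\big)(X,r)\,dr .
\end{split}
\end{equation}
In $J_0(P)$ we have $d\le2(T_*-t)$. By (\ref{ode}), for $X=P$ and small $r$ the two integrands are at least $cr^{-a-1}$. So $G_\tau(P)$ and $H_\tau(P)$ tend to $+\infty$ as $\tau\to T_*$.

Fix $\tau_1$ such that $G_{\tau_1}(P)>0$, $H_{\tau_1}(P)>0$, and $u,\partial_tu>0$ in $\Gamma_{\tau_1}\cap\Omega$. For all $\tau$ close to $T_*$, the functions $G_{\tau_1}$ and $H_{\tau_1}$ are positive on $\Gamma_\tau$ by continuity. By (\ref{incr}), so are $G_\tau$ and $H_\tau$. Fix such a $\tau$. There are $c,\vep_0>0$ such that, for all $\tilde\vfi$ near $\vfi$,
\begin{equation}\label{robust}
\tilde G_\tau\ge c,\quad \partial_{e_0}\tilde G_\tau\ge c,\quad |\partial_e\tilde G_\tau|\le c^{-1}\qquad\mbox{on }\Gamma_\tau\times\{|e|\le\vep_0\}.
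\end{equation}
By (\ref{restart}) and Lemma \ref{comp}(ii), we have $\tilde u\ge0$ in $\Gamma_\tau\cap\tilde\Omega$. For the same reason, if $X\in\Gamma_\tau\cap\tilde\Omega$ and $X+e\in\tilde\Omega$, then
\begin{equation}\label{cone}
\tilde u(X+e)\ge\tilde u(X)\qquad\mbox{provided that }|e'|\le c^2e_0,\ |e|\le\vep_0 .
\end{equation}

\step{Step 2: continuity of the blow-up time} Suppose that $\vfi_n\to\vfi$, and that the corresponding solutions $u_n$ exist for $t<T_*+\beta$, with $\beta>0$. Let $\tau<t<T_*$. By (\ref{cone}), for large $n$ we have $u_n\ge u_n(x_0,t)\ge0$ on a ball whose radius does not depend on $n$ or $t$. Lemma \ref{KO} gives $u_n(x_0,t)\le C$. In the limit $u(x_0,t)\le C$, contrary to (\ref{ode}). Since the blow-up time is lower semicontinuous, it follows that $\tilde T_*\to T_*$ as $\tilde\vfi\to\vfi$.

\step{Step 3: verification of {\rm (\ref{H})}} We cover $S\times\{T_*\}$ by the interiors of finitely many cones $\Gamma^j$ given by Step 1. They may be taken as small as we wish. By compactness and (C), there is $\beta>0$ such that the closed set
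$$
Z=\{0\le t\le T_*+\beta\}\setminus\bigcup_j{\rm int}\,\Gamma^j
$$
is contained in $\Omega$. By (B), (C) and Step 2, there is an open neighbourhood $\cU$ of $\vfi$ with the following properties. For $\tilde\vfi\in\cU$, the solution $\tilde u$ is defined and bounded on $Z$, we have $\tilde T_*<T_*+\beta$, and (\ref{robust}) holds for each $\Gamma^j$. In particular $\tilde S\times\{\tilde T_*\}\subset\bigcup_j\Gamma^j$, which proves the last assertion of the lemma. As $\tilde u\ge0$ in the cones, (\ref{H})(a) holds.

Let $\tilde\vfi\in\cU$, and let $\mu>0$ be small, so that $\tilde\vfi+\mu(0,\psi)\in\cU$. If $A$ is large enough, independently of $\mu$, then (\ref{robust}) gives on each of the cones
$$
\tilde G^\mu_\tau(\cdot,0)\le\tilde G_\tau(\cdot,0)+C\mu\le\tilde G_\tau\big(\cdot,(0,A\mu)\big).
$$
Suppose that $\tilde T_*(\mu)<\tilde T_*-A\mu$. By Lemma \ref{comp}(ii),
$$
0\le\tilde u^\mu(x,t)\le\tilde u(x,t+A\mu)\le C_\mu\qquad\mbox{in }\Gamma^j\cap\{t<\tilde T_*(\mu)\}.
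$$
Since $\tilde u^\mu$ is also bounded on $Z$, it is bounded up to its blow-up time. This contradicts Lemma \ref{comp}(iii), and (\ref{H})(b) follows.
\eop

\pfof{Theorem \ref{crit}} Condition (\ref{H}) is sufficient by Lemma \ref{second}, and necessary by Lemma \ref{open}.
\eop

\pfof{Theorem \ref{T}} By Lemma \ref{open} and Theorem \ref{crit}, $\cO_+$ is open. So is $\cO_-=-\cO_+$.

Fix $\vfi\in\cH$ and $\psi>0$. We claim that
\begin{equation}\label{quasi}
T_*(\mu)>\min\{T_*(\mu_1),T_*(\mu_2)\}\qquad\mbox{if }\mu_1<\mu<\mu_2\mbox{ and }T_*(\mu)<\infty .
\end{equation}
We may assume that $\mu=0$. Suppose that $T_*(\mu_i)\ge T_*$ for $i=1,2$. Take $x_0\in S$, $\tau=T_*/2$ and $e=(0,-\vep)$ with $\vep>0$ small. Lemma \ref{first} gives
$$
u^{\mu_1}(x,t-\vep)\le u(x,t)\le u^{\mu_2}(x,t-\vep)\qquad\mbox{in }J_\tau(P)\setminus\{P\}.
$$
The outer terms are bounded there, which contradicts Lemma \ref{comp}(iii). This proves (\ref{quasi}).

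Let $I_+$ be the set of $\mu$ such that $T_*(\nu)<T_*(\mu)<\infty$ for all $\nu>\mu$, and define $I_-$ in the same way with $\nu<\mu$. By (\ref{quasi}),
$$
\{\mu:\ T_*(\mu)<\infty\}=I_+\cup I_- .
$$
If $\mu\in I_+$ and $\nu>\mu$, then $T_*(\nu)$ is finite and $\nu\notin I_-$, so that $\nu\in I_+$. Thus $I_+$ is either empty or an interval unbounded from above, and on it $T_*(\cdot)$ is finite and strictly decreasing.

Let $\mu$ be interior to $I_+$, and pick $\nu<\mu$ in $I_+$. Since $T_*(\nu)>T_*(\mu)$, the solution $u^\nu$ is bounded on $\{t\le T_*(\mu)\}$. By (\ref{order}), the data $\vfi+\mu(0,\psi)$ satisfy (\ref{H})(a). They also satisfy (\ref{H})(b) if $T_*(\cdot)$ has a finite derivative at $\mu$. By Lebesgue's theorem on monotone functions and Theorem \ref{crit}, we conclude that $\vfi+\mu(0,\psi)\in\cO_+$ for almost every $\mu\in I_+$. Replacing $(\vfi,\mu)$ by $(-\vfi,-\mu)$, we find that $\vfi+\mu(0,\psi)\in\cO_-$ for almost every $\mu\in I_-$. This proves (ii).

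If $\vfi\in\cB$, then either $[0,\infty)\subset I_+$ or $(-\infty,0]\subset I_-$. In both cases $\vfi$ is a limit of elements of $\cO$, which completes the proof of (i). For radial data it is enough to take $\psi$ radial.
\eop

\begin{remark}{\rm
The restriction $N\le3$ is essential for the method, because $E_\tau$ is not positive in higher dimensions. We also used the $C^1$ regularity of the free wave, so the theorem does not cover rougher topologies such as that of the energy space. Finally, it describes $u$ near the first blow-up points only, and not along the whole graph of $T$.}
\end{remark}

We end with the size of the blow-up set. A radial solution which blows up away from the origin does so on a whole sphere, so the next statement concerns the full space $\cH$.

\begin{corollary}
The data in $\cO$ for which $S$ is a single point form a $G_\delta$ set which is dense in $\cB$.
\end{corollary}

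\pf By Lemma \ref{open}, the set $\{\vfi\in\cO:{\rm diam}\,S<\vep\}$ is open for each $\vep>0$. By Baire's theorem and Theorem \ref{T}, it suffices to show that it is dense in $\cO$. By symmetry we consider $\vfi\in\cO_+$.

Let $x_0$ be a point of $S$ of largest norm. Write $x_0=|x_0|\omega_0$ with $|\omega_0|=1$, and put $y_0=x_0+T_*\omega_0$. Then $x_0$ is the only point of $S$ with $|x-y_0|\le T_*$. Hence, for $\delta>0$ small, the set
$$
\Sigma=\{x:\ {\rm dist}(x,S)\le\delta,\ |x-y_0|\le T_*+\delta\}
$$
has diameter less than $\vep$. Choose a smooth $\psi\ge0$ supported in $\{|y-y_0|<\delta\}$, with $\psi(y_0)>0$. Since $\omega_0$ belongs to the support of $\sigma$, we have $\gamma(P)>0$. So Lemma \ref{first} applies for $\tau$ close to $T_*$.

Let $\mu>0$. By (\ref{diff1}) there is $\beta>0$ such that $u(x_0,t)\le u^\mu(x_0,t-\beta)$ for $\tau\le t<T_*$, as long as the right-hand side is defined. As $u(x_0,t)\to\infty$, this forces $T_*(\mu)<T_*$. If $|x-y_0|>T_*+\delta$, then $\gamma$ vanishes on $J_0((x,T_*))$, so that $u^\mu$ exists and equals $u$ in the interior of this cone. Such a point $x$ is therefore not in the blow-up set of $u^\mu$. For small $\mu$ the perturbed data lie in $\cO_+$, and by Lemma \ref{open} their blow-up set is within distance $\delta$ of $S$. It is thus contained in $\Sigma$.
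\eop

\end{document}
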